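\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\epsilon}
\newcommand{\lec}{\lesssim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\cost}{cost}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A converse to quantitative metric differentiation}
\author{Claude}
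\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantitative metric differentiation implies that a Lipschitz map from $\bR^n$ into a metric space is bi-Lipschitz on a large set whenever its image is large. We prove that this property characterizes uniform rectifiability: an Ahlfors regular metric space has it if and only if its dimension is an integer and it is uniformly rectifiable. We also prove a quantitative Besicovitch--Federer theorem for Ahlfors regular metric spaces. Either a ball lies near a big bi-Lipschitz piece of Euclidean space, or every $1$-Lipschitz map into a Euclidean space has a small $1$-Lipschitz perturbation under which the ball has small image. It follows that an Ahlfors $n$-regular space whose balls have large Urysohn $(n-1)$-width is uniformly rectifiable.\\
{\bf Mathematics Subject Classification (2020):} 28A75, 30L05, 26A16, 54E40.\\
{\bf Keywords:} uniform rectifiability, metric differentiation, bi-Lipschitz pieces, Carleson packing, Urysohn width.
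\end{abstract}

\section{Introduction}

Let $(X,d)$ be a complete metric space with more than one point. Suppose it carries a Borel measure $\mu$ that is Ahlfors $s$-regular for some real $s>0$, that is,
\[
C_0^{-1}r^s\le \mu(B(x,r))\le C_0r^s\qquad (x\in X,\ 0<r\le\diam X).
\]
Balls are closed. A ball of radius $r$ \emph{has a $D$-piece} if $s$ is an integer and the ball contains a set of measure at least $r^s/D$ that is $D$-bi-Lipschitz equivalent to a subset of $\bR^s$. The space is \emph{uniformly rectifiable} if, for some $D$, every ball of radius at most $\diam X$ has a $D$-piece. By \cite[Corollary 1.2]{Schul}, this is equivalent to the definition by big pieces of Lipschitz images used in \cite{BHS}.

Fix a system of dyadic cubes on $X$, as in Section \ref{s:prelim}. A cube $Q$ has a size $\ell(Q)$ and a center $x_Q$. We write $\Delta(Q)$ for its descendants, itself included, and put $B_Q=B(x_Q,2\ell(Q))$. Say that $Q$ is \emph{$\ve$-collapsed} by a map $f$ into a metric space $Y$ if there are $y,z\in B_Q$ with
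\[
d(y,z)\ge b\,\ell(Q)\qquad\text{and}\qquad d_Y(f(y),f(z))\le\ve\, d(y,z).
\]
Here $b>0$ is a constant that depends only on the system of cubes. Hausdorff content is denoted by $\cH^s_\infty$.

\begin{theorem}\label{t:main}
The following are equivalent. In {\rm(b)} and {\rm(c)}, $f$ ranges over all $1$-Lipschitz maps of $X$ into all metric spaces. In {\rm(c)} and {\rm(d)}, $B$ ranges over all balls of $(X,d)$ of radius $r\le\diam X$.
\begin{enumerate}[\rm(a)]
\item The dimension $s$ is an integer and $X$ is uniformly rectifiable.
\item For each $\delta>0$ there are $\ve>0$ and $C$ such that, for all $f$ and all cubes $R$,
\[
\sum\{\mu(Q):Q\in\Delta(R)\text{ is $\ve$-collapsed by $f$},\ \cH^s_\infty(f(Q))>\delta\mu(Q)\}\le C\mu(R).
\]
\item For each $\gamma>0$ there are $L$ and $\theta>0$ such that, whenever $\cH^s_\infty(f(B))\ge\gamma r^s$, the map $f$ is $L$-bi-Lipschitz on a set $F\subset B$ with $\mu(F)\ge\theta r^s$.
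\item For each $M$ there are $L$ and $\theta>0$ with the following property. If $d'\le d$ is a metric on $X$ and $\mu(B_{d'}(x,t))\le Mt^s$ for all $x$ and $t$, then every $B$ contains a set $F$ with $\mu(F)\ge\theta r^s$ on which $d\le Ld'$.
\end{enumerate}
The constants in each condition depend only on those in any other, and on $s$ and $C_0$.
\end{theorem}

The tools of the proof also give a dichotomy that holds in each individual ball.

\begin{theorem}\label{t:crush}
For $q\ge1$ and $\gamma>0$ there is $D=D(s,C_0,q,\gamma)$ such that every ball $B=B(x_0,r)$ with $r\le\diam X$ satisfies at least one of the following.
\begin{enumerate}[\rm(i)]
\item $B(x_0,2r)$ has a $D$-piece.
\item For every $1$-Lipschitz $f:X\to\bR^q$ there is a $1$-Lipschitz $g:X\to\bR^q$ with
\[
\sup_B|g-f|\le\gamma r\qquad\text{and}\qquad\cH^s(g(B))\le\gamma r^s.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:width}
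Suppose that $s=n$ is an integer and $c>0$. Assume that no ball of radius $r\le\diam X$ admits a continuous map to an $(n-1)$-dimensional simplicial complex whose fibers have diameter at most $cr$. Then $X$ is uniformly rectifiable, with a constant depending only on $n$, $C_0$ and $c$.
\end{corollary}

For $X=\bR^n$, condition (c) is due to David \cite{David} and Jones \cite{Jones} when the target is Euclidean, and to Schul \cite{Schul} in general. The question of which other spaces share this property goes back to David and Semmes \cite{DS97}. Le Donne, Li and Rajala \cite{LLR} showed that the Heisenberg group does not. The result closest to Theorem \ref{t:main} is that of Li and Schul \cite{LS}. Under a lower density assumption, they characterize rectifiable spaces by the existence of bi-Lipschitz pieces of positive measure, with no control on the size of the pieces or on the constants. Theorem \ref{t:main} is the uniform counterpart of their result. To our knowledge it is new even for subsets of Euclidean space. Its conditions do not presuppose integer dimension or any comparison with a model space, unlike the characterizations of Bate, Hyde and Schul \cite{BHS}. For Euclidean sets, Merlo \cite{Merlo} recently obtained a converse of a different kind, deducing uniform rectifiability from the approximation of Lipschitz functions by affine functions.

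Theorem \ref{t:crush} makes quantitative a theorem of Bate \cite{Bate}, the metric substitute for the Besicovitch--Federer projection theorem: a typical $1$-Lipschitz map sends a purely unrectifiable set of finite measure and positive lower density to a null set. We do not assert that (i) and (ii) exclude each other. Topological conditions like the one in Corollary \ref{c:width} were known to imply uniform rectifiability for Euclidean sets \cite{DS00} and for certain metric manifolds \cite{GCD}. A qualitative statement for general metric spaces appears in \cite{DLD}.

Condition (b) is a coordinate-free consequence of the following theorem of Azzam and Schul, which quantifies Kirchheim's metric differentiation theorem \cite{Kirchheim}. For a map $h$ of $\bR^n$ into a metric space $Y$ and a Euclidean cube $I$, let
\[
\md_h(I)=\frac1{\side(I)}\inf_{N}\sup_{u,v\in I}\big|d_Y(h(u),h(v))-N(u-v)\big|,
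\]
where $N$ ranges over the seminorms on $\bR^n$.

\begin{theorem}[\cite{AS}]\label{t:AS}
If $h$ is $L$-Lipschitz and $I_0$ is a dyadic cube, then the dyadic cubes $I\subset I_0$ with $\md_h(3I)>\delta L$ have total volume at most $C_{\delta,n}\vol(I_0)$.
\end{theorem}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d) follow from this by familiar arguments. The substance of Theorem \ref{t:main} is (d)$\Rightarrow$(a). A space can fail to be uniformly rectifiable through defects at scales arbitrarily far apart, so we do not pass to limits. Instead we build charts one coordinate at a time on stopping-time trees. Suppose a partial chart collapses many cubes. Either a further coordinate can be added, or the collapsed pairs can be pulled together without harming Ahlfors regularity, and the latter is forbidden by (d).

Several ideas are borrowed. Pulling pairs together is the shortcut construction of \cite{LLR}, and \cite{LS} applies it to the fibers of a partial chart. Flattening a function by an infimum over paths comes from \cite{ACP,Bate}. Counting sheets of an open map goes back to \cite{David}; see also \cite{BL}. The coding argument is from \cite{Jones}, and the gluing of a corona decomposition follows the scheme of \cite{DS91}. The new ingredients are Lemma \ref{l:chain}, a finite inequality that takes the place of Alberti representations, and Proposition \ref{p:main}.

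Section \ref{s:prelim} contains the lemmas common to both theorems. We prove Theorem \ref{t:main} in Section \ref{s:main}, and Theorem \ref{t:crush} and its corollary in Section \ref{s:crush}.

\section{Preliminaries}\label{s:prelim}

We write $A\lec B$ if $A\le CB$ with $C$ depending on $s$, $C_0$ and any parameters shown as subscripts. Recall that $\mu$ is comparable to $\cH^s$.

\subsection{Cubes and trees}

We use the cubes of David and Christ \cite{David,Christ}. There are constants $\varrho\in(0,\frac12]$ and $a,\tau\in(0,1)$, depending on $s$ and $C_0$, and nested Borel partitions of $X$ indexed by the integers $j$ with $\varrho^j\le\diam X$. A cube $Q$ of the $j$th partition has size $\ell(Q)=\varrho^j$ and satisfies
\begin{gather}
B(x_Q,a\ell(Q))\subset Q,\qquad a\ell(Q)<\diam Q\le\ell(Q),\label{e:cube}\\
\mu\{x\in Q:\dist(x,X\setminus Q)\le t\ell(Q)\}\lec t^\tau\mu(Q)\qquad(t>0).\label{e:layer}
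\end{gather}
Cubes remember their generation, and an inclusion between cubes means descent. We set $b=a\varrho$. The \emph{mass} of a family $\cF$ of cubes is $\|\cF\|=\sum_{Q\in\cF}\mu(Q)$. Summing \eqref{e:layer} over generations gives
\begin{equation}\label{e:edge}
\big\|\{Q\in\Delta(R):\dist(Q,X\setminus R)\le A\ell(Q)\}\big\|\lec_A\mu(R).
\end{equation}

The next two facts are standard.

\begin{lemma}\label{l:standard}
\begin{enumerate}[\rm(1)]
\item Let $F\subset X$ and $A\ge2$. Consider the cubes $Q\in\Delta(R)$ such that $\dist(x_Q,F)\le A\ell(Q)$ and $\dist(y_Q,F)\ge\ell(Q)/A$ for some $y_Q\in B_Q$. They have mass $\lec_A\mu(R)$.
\item Let $\cF$ be a family of cubes. Suppose that for each $Q\in\cF$, the points of $Q$ that lie in at most $N$ cubes of $\cF\cap\Delta(Q)$ have measure at least $\theta\mu(Q)$. Then $\|\cF\cap\Delta(R)\|\le N\theta^{-1}\mu(R)$ for every $R$.
\end{enumerate}
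\end{lemma}

\begin{proof}
For (1), the distance to $F$ is comparable to $\ell(Q)$ on $B(y_Q,\ell(Q)/2A)$, so these balls have bounded overlap. For (2), the points lying in more than $iN$ cubes of $\cF\cap\Delta(R)$ have measure at most $(1-\theta)^i\mu(R)$, by induction on $i$.
\end{proof}

A \emph{tree} with top $R$ is a family $\cT\subset\Delta(R)$ that contains $R$ and every cube between $R$ and a member of $\cT$. The \emph{weight} of a collection of trees is the sum of the measures of their tops. We use three operations.

\begin{enumerate}[(T1)]
\item If $\cF\subset\cT$, then $\cT$ is the union of the single cubes of $\cF$ and of trees disjoint from $\cF$, with total weight at most $\mu(R)+2\|\cF\|$. Indeed, the tops of the latter trees are $R$ or children of cubes in $\cF$.
\item A cover of $\cT$ by trees can be refined to a partition into trees of no larger weight. To see this, assign trees of the cover to cubes from the top down. A cube keeps the tree of its parent if it belongs to it. Otherwise it starts a new part and takes any tree containing it. No tree is taken twice along the cubes containing a given point, which bounds the weight.
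\item Finitely many partitions of $\cT$ into trees have a common refinement whose weight is at most the sum of their weights. One cuts at all the tops.
\end{enumerate}

Call a tree \emph{$\ve$-charted} if there is a $1$-Lipschitz map $X\to\bR^{\lfloor s\rfloor}$ by which none of its cubes is $\ve$-collapsed. An \emph{$\ve$-atlas} for $\cT$ is a cover of $\cT$ by single cubes and $\ve$-charted trees.

\begin{lemma}\label{l:glue}
Let $\cT$ be a tree with top $R$ that has an $\ve$-atlas of weight at most $M\mu(R)$. Let $G$ be the set of $x\in R$ such that every cube of $\Delta(R)$ containing $x$ is in $\cT$. If $\mu(G)\ge\theta\mu(R)$ with $\theta>0$, then $s$ is an integer, and a subset of $G$ of measure at least $\theta\mu(R)/2$ is $D$-bi-Lipschitz equivalent to a subset of $\bR^s$. Here $D$ depends only on $\ve,M,\theta,s,C_0$.
\end{lemma}

\begin{proof}
Let $n=\lfloor s\rfloor$. If $n=0$, there are no charted trees, by \eqref{e:cube}. Then $\|\cT\|<\infty$ and $\mu(G)=0$. So $n\ge1$. By (T2) we may assume that the atlas is a partition.

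For a top $T$ of this partition, let $P_T$ consist of the centers of the maximal tops strictly below $T$, together with the points of $G\cap T$ that lie in no such top. We claim that there is $\psi_T:P_T\to\bR^n$ with $|\psi_T|\lec\ell(T)$ and
\begin{equation}\label{e:psi}
\ve\, d(p,p')\lec|\psi_T(p)-\psi_T(p')|\lec d(p,p').
\end{equation}
If the tree of $T$ is a single cube, then $P_T$ consists of boundedly many $b\ell(T)$-separated points. We send them to consecutive multiples of a vector of length $\ell(T)$. Otherwise take $\psi_T=\phi-\phi(x_T)$, where $\phi$ is the chart. Given distinct $p,p'\in P_T$, let $Q$ be the smallest cube of the tree of $T$ that contains $p$ and has $\ell(Q)\ge d(p,p')$. The child of $Q$ containing $p$ either has size less than $d(p,p')$, or is a top with center $p$ that does not contain $p'$. In both cases $d(p,p')\ge b\ell(Q)$. Since $Q$ is not collapsed, \eqref{e:psi} follows.

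Remove from $G$ the points that lie in more than $4M/\theta$ tops. For each top $T$, remove also the points of $T$ within $\eta\ell(T)$ of $X\setminus T$. By \eqref{e:layer}, for small $\eta$ the remaining set $F$ has measure at least $\theta\mu(R)/2$. For $x\in F$ let $T_0\supset\dots\supset T_k$ be the tops containing $x$. Put $p_i=x_{T_i}$ for $i\le k$ and $p_{k+1}=x$, and define
\[
\Psi(x)=\sum_{i=0}^k\kappa^i\psi_{T_i}(p_{i+1}),
\]
where $\kappa$ is a small multiple of $\ve$.

Let $x\ne x'$ be points of $F$, and let $i$ be the first index at which they do not have a common top $T_{i+1}$. Let $p,p'\in P_{T_i}$ be the corresponding points $p_{i+1}$. Let $\ell$ be the larger of the sizes of their tops $T_{i+1}$, a missing top having size $0$. Then
\[
d(p,p')\ge a\ell,\qquad d(x,x')\ge\eta\ell,\qquad|d(x,x')-d(p,p')|\le2\ell .
\]
So $d(x,x')$ and $d(p,p')$ are comparable. In $\Psi(x)-\Psi(x')$ the terms before the $i$th cancel, and those after it have total size $\lec\kappa^{i+1}\ell$. By \eqref{e:psi} the $i$th term dominates. As $i\le4M/\theta$, the map $\Psi$ is bi-Lipschitz with a controlled constant. Since $\cH^s(F)>0$, we must have $s=n$.
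\end{proof}

\subsection{Open cubes}

Let $\phi:X\to\bR^k$ be $1$-Lipschitz and let $\Lambda\ge1$. A cube $Q$ is \emph{$\Lambda$-open} for $\phi$ if, for every $x\in Q$ and every unit vector $\xi\in\bR^k$, there is $y\in B(x,\Lambda\ell(Q))$ with
\[
\xi\cdot(\phi(y)-\phi(x))\ge\ell(Q)/\Lambda .
\]
When $k=0$ every cube is open. A tree is $\Lambda$-open if all its cubes are.

\begin{lemma}\label{l:open}
Let $\cT$ be a $\Lambda$-open tree for $\phi:X\to\bR^k$, with top $R$. If $k\ge s$, then $\cT$ has an $\ve$-atlas of weight $\lec_{\Lambda,k}\mu(R)$, where $\ve>0$ depends only on $\Lambda,s,C_0$.
\end{lemma}

\begin{proof}
We show that the mass of $\cT$ is $\lec_{\Lambda,k}\mu(R)$ if $k>s$, and that the same bound holds for the $\ve$-collapsed cubes of $\cT$ if $k=s$. The lemma then follows from (T1). For these estimates we may truncate $\cT$ and assume it is finite. Constants may depend on $\Lambda$ and $k$.

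For a large constant $A$, let $\partial\cT$ be the family of cubes $P\notin\cT$ for which some $Q\in\cT$ satisfies
\[
\dist(P,Q)\le A\ell(Q),\qquad \ell(Q)/A\le\ell(P)\le\ell(Q).
\]
We claim that $\|\partial\cT\|\lec\mu(R)$. If $P$ is disjoint from $R$, then $Q$ is counted in \eqref{e:edge}, and each $Q$ serves boundedly many $P$. Otherwise $P$ lies in a maximal cube $S$ of $\Delta(R)\setminus\cT$. Either $Q$ is disjoint from $S$, and then $\dist(P,X\setminus S)\le A^2\ell(P)$, or $S\subset Q$, and then $\ell(P)\ge\ell(S)/A$. By \eqref{e:edge} the cubes $P$ inside $S$ have mass $\lec\mu(S)$. The cubes $S$ are disjoint, so the claim follows.

Next we find $c>0$ with the following property.
\begin{quote}
$(*)$ If $Q\in\cT$, $y\in B_Q$ and $|v-\phi(y)|\le c\ell(Q)$, then there is $P\in\partial\cT$ with $\ell(P)\le\ell(Q)$, $P\subset B(y,b\ell(Q)/4)$ and $|\phi(x_P)-v|\le A\ell(P)$.
\end{quote}
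Let $\kappa^2=1-\varrho/(4\Lambda^4)$, $c=b(1-\kappa)/8$ and $r_i=c\kappa^i\ell(Q)$. Starting at $z_0=y$, we construct points $z_i$ with $e_i:=|v-\phi(z_i)|\le r_i$. Let $Q_i$ be the cube containing $z_i$ with
\[
\varrho r_i/(2\Lambda^3)<\ell(Q_i)\le r_i/(2\Lambda^3),
\]
and stop if $Q_i\notin\cT$. If $Q_i\in\cT$ and $e_i\le r_i/2$, put $z_{i+1}=z_i$. Otherwise use openness in the direction of $v-\phi(z_i)$ to choose $z_{i+1}$. Then $d(z_i,z_{i+1})\le\Lambda\ell(Q_i)\le r_i$ and
\[
e_{i+1}^2\le e_i^2-\frac{2e_i\ell(Q_i)}{\Lambda}+\Lambda^2\ell(Q_i)^2\le e_i^2-\frac{e_i\ell(Q_i)}{\Lambda}\le r_{i+1}^2 .
\]
The process stops because $\cT$ is finite. Its last cube is near, and comparable in size to, the preceding one (or $Q$, if there is none). So it satisfies $(*)$ when $A$ is large.

Suppose $k>s$. Apply $(*)$ with $y=x_Q$ and compare volumes in $\bR^k$. This gives
\[
\ell(Q)^s\lec\sum_{P}\ell(P)^s\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{k-s},
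\]
where the sum is over $P\in\partial\cT$ with $P\subset B_Q$ and $\ell(P)\le\ell(Q)$. Summing over $Q$, we get a convergent geometric series for each $P$. Thus $\|\cT\|\lec\|\partial\cT\|\lec\mu(R)$.

Suppose $k=s$, and put $\ve=c/8$. For $v\in\bR^s$ let
\[
\Gamma(v)=\{x_P:P\in\partial\cT,\ |\phi(x_P)-v|\le A\ell(P)\},
\]
so that $\int\#\Gamma(v)\,dv\lec\mu(R)$. Say that $Q$ \emph{splits} a finite set $\Gamma$ if $B(x_Q,3\ell(Q))$ contains two points of $\Gamma$ at distance at least $b\ell(Q)/2$. If $Q\in\cT$ is $\ve$-collapsed, with pair $y,z$, then $(*)$ applied at $y$ and at $z$ shows that $Q$ splits $\Gamma(v)$ for every $v\in B(\phi(y),c\ell(Q)/2)$. It therefore suffices to show that $\lec\#\Gamma$ cubes split $\Gamma$.

Choose increasing maximal $\varrho^j$-separated sets $\Gamma_j\subset\Gamma$, for $j\in\bZ$, and fix $h$ with $\varrho^h<b/8$. If a cube $Q$ of size $\varrho^j$ splits $\Gamma$, then $B(x_Q,4\ell(Q))$ contains two distinct points of $\Gamma_{j+h}$. They cannot both belong to $\Gamma_{j-h}$. A given point lies in $\Gamma_{j+h}\setminus\Gamma_{j-h}$ for at most $2h$ values of $j$, so it is charged by boundedly many cubes.
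\end{proof}

\subsection{Blocked cubes}

Fix a $1$-Lipschitz map $\phi:X\to\bR^k$ and numbers $\Theta\ge0$, $\Lambda\ge2$. A cube $Q$ is \emph{passable} for a $1$-Lipschitz function $g:X\to\bR$ if, for every $x\in Q$ and each choice of sign, there is $y\in B(x,\Lambda\ell(Q))$ with
\begin{equation}\label{e:pass}
\pm(g(y)-g(x))\ge\ell(Q)+\Theta|\phi(y)-\phi(x)| .
\end{equation}
Otherwise $Q$ is \emph{blocked} for $g$. A tree is passable if all its cubes are.

A \emph{chain} is a finite sequence of points of $X$, and its \emph{steps} are the consecutive pairs. For a step $e=(z,z')$ we write $|e|=d(z,z')$ and $\partial_eg=g(z')-g(z)$. The next lemma says that steps made inside many blocked cubes contribute almost nothing to the increase of $g$, beyond what $\phi$ accounts for.

\begin{lemma}\label{l:chain}
For $0<\ve<1$ and $\Theta\ge0$ there are $\Lambda\ge2$ and an integer $m\ge1$ with the following property. Consider a chain from $x$ to $y$ in which some steps are marked, and let $t>0$. Suppose that each marked step has both endpoints in $B_Q$ for $m$ cubes $Q$ that are blocked for $g$ and have distinct sizes at most $t$. Then
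\[
g(y)-g(x)\le\sum_{e\ \mathrm{unmarked}}|\partial_eg|+\Theta\sum_e|\partial_e\phi|+\ve\sum_e|e|+\Lambda t .
\]
\end{lemma}

\begin{proof}
Let $\beta=2(4+3\Theta)/\ve$, $\Lambda=2\beta+3$ and $m\ge64/\ve$. For a blocked cube $Q$, fix a point and a sign for which \eqref{e:pass} has no solution, and put $\lambda=\beta\ell(Q)$. Every $z\in B_Q$ is within $3\ell(Q)$ of that point. Hence, with that sign,
\begin{equation}\label{e:block}
\pm(g(z')-g(z))\le\tfrac{\ve}{2}\lambda+\Theta|\phi(z')-\phi(z)|\qquad(z\in B_Q,\ d(z,z')\le2\lambda).
\end{equation}

Lay the steps end to end as subintervals of $[0,T]$, where $T=\sum|e|$. A \emph{run} is a block of consecutive steps. Each marked step $e$ comes with $m$ distinct numbers $\lambda$, all larger than $|e|$, and a sign for each. Let $J(e,\lambda)$ be the shortest run of length at least $\lambda$ that begins with $e$ if the sign is $+$, or ends with $e$ if it is $-$. Call this run admissible if it exists and has length at most $2\lambda$. By \eqref{e:block}, the increase of $g$ along an admissible run $J$ is at most
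\begin{equation}\label{e:run}
\sum_{e\in J}\big(\tfrac{\ve}{2}|e|+\Theta|\partial_e\phi|\big).
\end{equation}
Go through the admissible runs in order of decreasing $\lambda$, and accept a run if it shares no step with those already accepted.

Let $Z_\lambda\subset[0,T]$ consist of $0$, $T$, and the endpoints of all steps and all accepted runs of length at least $\lambda$. Suppose a marked step $e$ lies in no accepted run. We claim that $e$ lies in the $2\lambda$-neighborhood of $Z_\lambda$ for each of its numbers $\lambda$. If $J(e,\lambda)$ does not exist, then $e$ is within $\lambda$ of $0$ or $T$. If it is too long, then its step farthest from $e$ has length more than $\lambda$, and $e$ is within $\lambda$ of that step. If it was rejected, then it meets an accepted run of length at least $\lambda$ that does not contain $e$. This proves the claim.

The numbers $\lambda$ are at most $\beta t$ and lie in a geometric sequence of ratio $\varrho\le\frac12$. So the total length of these marked steps is at most
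\[
\frac1m\sum_\lambda4\lambda\,\#Z_\lambda\le\frac{16\beta t+32T}{m}\le\Lambda t+\frac{\ve}{2}T .
\]
On them use $\partial_eg\le|e|$, on the accepted runs use \eqref{e:run}, and add the remaining unmarked steps.
\end{proof}

Let $\cG$ be a finite set of $1$-Lipschitz functions and let $0<\omega<1$. A cube $U\in\Delta(R)$ is \emph{sealed in $R$ for $\cG$} if, for each $g\in\cG$, at least $m$ cubes $Q$ with $U\subset Q\subset R$ and $\ell(Q)\le\omega\ell(R)$ are blocked for $g$. Descendants of a sealed cube are sealed, and sealed cubes have size at most $\omega\ell(R)$.

\begin{lemma}\label{l:unsealed}
The cubes of $\Delta(R)$ that are not sealed in $R$ have a cover of weight $\lec_{m,\#\cG}\mu(R)$ by trees in $\Delta(R)$, each of which is a single cube or is passable for some $g\in\cG$. The constant also depends on $\omega$.
\end{lemma}

\begin{proof}
The cubes at which the condition fails for a given $g$ form a tree with top $R$. Each point lies in at most $m+1+\log_2(1/\omega)$ cubes of this tree that are blocked for $g$. Apply (T1).
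\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Consequences of uniform rectifiability}

\begin{proof}[Proof that {\rm(a)} implies {\rm(b)}]
Write $s=n$, and regard $f$ as a map into $\ell^\infty$. Let $\cF$ be the family of $\ve$-collapsed cubes with $\cH^n_\infty(f(Q))>\delta\mu(Q)$, where $\ve\le b/4$ will be chosen. Fix a cube $R$. There is a $D$-bi-Lipschitz map $\psi$ from a subset of $\bR^n$ onto a set $F\subset R$ with $\mu(F)\gtrsim_D\mu(R)$. By Chebyshev's inequality and Lemma \ref{l:standard}(2), it suffices to show that the cubes of $\cF\cap\Delta(R)$ that meet $F$ have mass $\lec_{D,\ve}\mu(R)$.

Extend $f\circ\psi$ to a $D$-Lipschitz map $h:\bR^n\to\ell^\infty$. If $Q$ meets $F$, then $\psi^{-1}(F\cap B(x_Q,3\ell(Q)))$ lies in $3I$ for a dyadic cube $I$ of side comparable to $D\ell(Q)$. Each $I$ arises from boundedly many $Q$. By Lemma \ref{l:standard}(1) and Theorem \ref{t:AS}, apart from a family of mass $\lec_{D,\ve}\mu(R)$, the cubes $Q\in\Delta(R)$ meeting $F$ have two properties:
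\begin{itemize}
\item every point of $B_Q$ is within $\ve\ell(Q)$ of $F$;
\item some seminorm $N$ satisfies $\big|\,|h(u)-h(v)|-N(u-v)\big|\le\ve\ell(Q)$ on $3I$.
\end{itemize}
In particular $N\le(D+1)|\cdot|$. If such a cube is $\ve$-collapsed, we obtain $u,v\in3I$ with $|u-v|\gtrsim_D\ell(Q)$ and $N(u-v)\lec\ve\ell(Q)$. Cover $3I$ by $\lec_D\ve^{1-n}$ tubes of width $\ve\ell(Q)$ parallel to $u-v$. The image of each under $h$ has diameter $\lec_D\ve\ell(Q)$, and $f(Q)$ lies within $\ve\ell(Q)$ of $h(3I)$. Hence $\cH^n_\infty(f(Q))\lec_D\ve\mu(Q)$. So $Q\notin\cF$ once $\ve$ is small in terms of $\delta$ and $D$.
\end{proof}

\begin{proof}[Proof that {\rm(b)} implies {\rm(c)}]
Cover $B$ by boundedly many cubes of size comparable to $r$, and let $\delta$ be a small multiple of $\gamma$. Discard from $B$ the descendants $Q$ of these cubes with $\cH^s_\infty(f(Q))\le\delta\mu(Q)$. Summing over the maximal ones shows that the image of the discarded set has content at most $\gamma r^s/2$. So one of the covering cubes, say $R$, meets the remainder in a set $G$ with $\mu(G)\gtrsim\gamma r^s$.

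Let $\cF$ be the family of $\ve$-collapsed cubes of $\Delta(R)$ that meet $G$. By (b) there is a controlled $N$ such that half of $G$, in measure, lies in at most $N$ of the balls $B_Q$, $Q\in\cF$. For each $Q\in\cF$ choose, independently and uniformly, one of the boundedly many cubes of size $\varrho\ell(Q)$ that meet $B_Q$. Let $F$ be the set of $x\in G$ that lie in the chosen cube for every $Q\in\cF$ with $x\in B_Q$. The expected measure of $F$ is at least $c^N\mu(G)/2$, with $c\gtrsim1$, and we fix a choice achieving this.

Given distinct $x,y\in F$, take $Q\ni x$ in $\Delta(R)$ with $\varrho\ell(Q)<d(x,y)\le\ell(Q)$. Both points lie in $B_Q$, and they cannot lie in one cube of size $\varrho\ell(Q)$. So $Q$ is not $\ve$-collapsed, and $d_Y(f(x),f(y))>\ve\, d(x,y)$.
\end{proof}

To see that (c) implies (d), apply (c) to the identity map $(X,d)\to(X,d')$. The image of $B$ has content at least $\mu(B)/M$.

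\subsection{Shortcuts}

The following trichotomy is the main step.

\begin{proposition}\label{p:main}
Assume {\rm(d)} and let $\Theta\ge1$. There are $\ve>0$, $\Lambda$ and $M$ such that, for every $1$-Lipschitz $\phi:X\to\bR^k$ and every cube $Q_0$, the family $\Delta(Q_0)$ has a cover of weight at most $M\mu(Q_0)$ by trees in $\Delta(Q_0)$ of three kinds:
\begin{enumerate}[\rm(1)]
\item single cubes;
\item trees with no cube $\ve$-collapsed by $\phi$;
\item trees that are passable for some $1$-Lipschitz function, with respect to $\phi,\Theta,\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
The order in which constants are chosen is important. Put
\[
C_1=\Theta+2,\qquad K=C_1+2,\qquad M_0=3C_0(12C_1)^s .
\]
Let $L\ge1$ and $\theta$ be given by (d) for $M_0$. After decreasing $\theta$, the set that (d) provides in $B(x_Q,a\ell(Q))$ has measure at least $3\theta\mu(Q)$, for any cube $Q$. Put $\ve=1/(10L)$, and take $\Lambda,m$ from Lemma \ref{l:chain}. We will then choose a large integer $N$, a small $\eta\in(0,1)$, and a large integer $h$, in this order. Put $\omega=\eta/(\Lambda+2)$.

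For each cube $R$, fix an $\omega\ell(R)$-net of $R$ with $\lec_\omega1$ points. ``Sealed in $R$'' will refer to the functions $d(p,\cdot)$ with $p$ in this net. Let $\cS(R)$ be the family of maximal cubes that are both sealed in $R$ and $\ve$-collapsed by $\phi$. The \emph{successors} of $R$ are the cubes $h$ generations below a cube of $\cS(R)$. Let $\cR_1=\{Q_0\}$, and let $\cR_{j+1}$ consist of the successors of the cubes in $\cR_j$. Each $\cR_j$ is a disjoint family.

\medskip
\noindent{\bf Claim.} For every $Q_0$ we have $\|\cR_{N+1}\|\le(1-\theta)\mu(Q_0)$.
\medskip

Assume the Claim. Applying it repeatedly gives $\sum_j\|\cR_j\|\le N\theta^{-1}\mu(Q_0)$. So it suffices to cover, with weight $\lec_{m,\omega,h}\mu(R)$, those cubes whose smallest ancestor in $\bigcup_j\cR_j$ is a given $R$. Those not sealed in $R$ are covered by Lemma \ref{l:unsealed}. Those that are sealed but not contained in a cube of $\cS(R)$ form trees of the second kind, with disjoint tops. The rest lie fewer than $h$ generations below $\cS(R)$ and have mass at most $h\mu(R)$.

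We now prove the Claim by contradiction. Suppose $\|\cR_{N+1}\|>(1-\theta)\mu(Q_0)$.

\medskip
\noindent{\it Step 1: choice of the shortcuts.}
For each $\ve$-collapsed cube $S$ fix a pair $\sigma=\{y_\sigma,z_\sigma\}\subset B_S$ as in the definition, and write $S_\sigma=S$. Put
\[
|\sigma|=d(y_\sigma,z_\sigma)\in[b\ell(S),4\ell(S)],\qquad B_\sigma=B(y_\sigma,K|\sigma|).
\]
Start with $\cR_1'=\cR_1$. Given $\cR_j'\subset\cR_j$ with $j\le N$, make three selections.
\begin{itemize}
\item Among the cubes $S\in\cS(R)$ with $R\in\cR_j'$ and $\dist(S,X\setminus R)\ge2\eta\ell(R)$, take a finite family $\cS_j'$ that omits mass at most $\eta\mu(Q_0)$.
\item Among the pairs of the cubes in $\cS_j'$, choose greedily, by decreasing $|\sigma|$, a family $\Sigma_j$ with disjoint balls $B_\sigma$. With $K'=2K+3/b$,
\begin{equation}\label{e:vitali}
\bigcup\cS_j'\subset\bigcup_{\sigma\in\Sigma_j}B(y_\sigma,K'|\sigma|).
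\end{equation}
\item Let $\cR_{j+1}'$ consist of the cubes $R'$ that lie $h$ generations below a cube of $\cS_j'$ and satisfy $\dist(R',\sigma)\ge K\ell(R')$ for every $\sigma\in\Sigma_j$.
\end{itemize}

The first selection loses measure $\lec\eta^\tau\mu(Q_0)$, by \eqref{e:layer}. For the third, put $\zeta=\varrho^{h/2}$, and suppose $R'\subset S\in\cS_j'$ is discarded because of $\sigma$. If $\ell(S_\sigma)<\zeta\ell(S)$, then $S_\sigma$ is disjoint from $S$, so all points of $R'$ are within $(K+3)\zeta\ell(S)$ of $X\setminus S$. Otherwise all points of $R'$ are within $(K+1)\zeta\ell(S_\sigma)$ of $\sigma$. The cubes of $\cS_j'$ are disjoint, so the loss is $\lec_K(\zeta^\tau+\zeta^s)\mu(Q_0)$. Given $N$, we choose $\eta$ and $h$ so that the total loss in $N$ rounds is at most $\theta\mu(Q_0)$. Then
\begin{equation}\label{e:survive}
G:=\bigcup\cR_{N+1}'\quad\text{satisfies}\quad\mu(G)\ge(1-2\theta)\mu(Q_0).
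\end{equation}

Call the members of $\Sigma_1\cup\dots\cup\Sigma_N$ \emph{shortcuts}, and the members of $\cR_1'\cup\dots\cup\cR_N'$ \emph{roots}. A shortcut $\sigma$ is \emph{under} a root $R$ if $S_\sigma\subset R$. We record two properties.
\begin{enumerate}[(P1)]
\item If $\sigma$ is under $R$, then $S_\sigma$ is sealed in $R$, $|\sigma|<\ell(R)$, and $\dist(\sigma,X\setminus R)\ge\eta\ell(R)$.
\item If a shortcut $\sigma'\ne\sigma$ meets $B_\sigma$, then $\sigma'$ is under a root of size at most $|\sigma|$. In particular $|\sigma'|<|\sigma|$.
\end{enumerate}
Property (P1) follows from the first selection, since $\ell(S_\sigma)\le\omega\ell(R)$. For (P2), let $\sigma\in\Sigma_j$ and $\sigma'\in\Sigma_{j'}$. The second selection excludes $j'=j$. If $j'<j$, then $\sigma$ lies in a root $R\in\cR_{j'+1}'$. This gives $K\ell(R)\le\dist(R,\sigma')\le K|\sigma|$, contrary to (P1). So $j'>j$, and $\sigma'$ is under a root $R\in\cR_{j+1}'$ with $K\ell(R)\le\dist(R,\sigma)\le K|\sigma|$.

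We now allow a step of a chain that joins the two points of a shortcut to \emph{use} that shortcut. Such a step costs $\ve|e|$, and any other step, called ordinary, costs $|e|$. Let $d'(x,y)$ be the infimum of the total cost of chains from $x$ to $y$. This is a metric with $\ve d\le d'\le d$. Note that both $|\partial_e\phi|$ and $\ve|e|$ are at most the cost of $e$.

\medskip
\noindent{\it Step 2: if every shortcut used by a chain from $x$ to $y$ is under a root of size at most $t$, then}
\begin{equation}\label{e:step2}
d(x,y)\le C_1\cost+t .
\end{equation}

First suppose that $x$ lies in a root $R$ and that all shortcuts used are under $R$. Choose $p$ in the net of $R$ with $d(p,x)\le\omega\ell(R)$, and let $g=d(p,\cdot)$. Mark the steps that use shortcuts. Since $\sigma\subset B_Q$ for every ancestor $Q$ of $S_\sigma$, property (P1) lets us apply Lemma \ref{l:chain}. It gives
\begin{equation}\label{e:oneroot}
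d(x,y)\le g(y)-g(x)+2\omega\ell(R)\le C_1\cost+\eta\ell(R).
\end{equation}

In general, assign to each shortcut used the largest root of size at most $t$ that it is under. Two such roots are equal or disjoint. Split the chain into maximal blocks that begin and end with a shortcut and whose shortcuts all have the same root, separated by stretches of ordinary steps. Apply \eqref{e:oneroot} to each block. Suppose a block with root $R$ is followed by another block. Then the stretch between them costs at least $\eta\ell(R)$, by (P1). Since $C_1\ge2$, that stretch pays for its own length and for the error term of the block. The error term of the last block is at most $t$, and \eqref{e:step2} follows.

\medskip
\noindent{\it Step 3: a chain that starts in a shortcut $\sigma$, does not use $\sigma$, and ends outside $B_\sigma$ costs at least $|\sigma|$.}

Stop the chain at its first point outside $B_\sigma$. The shortcuts it has used all meet $B_\sigma$. By (P2) and \eqref{e:step2},
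\[
(K-1)|\sigma|\le C_1\cost+|\sigma| ,
\]
and $K-2=C_1$.

\medskip
\noindent{\it Step 4: if a chain of distinct points from $x$ to $y$ uses only shortcuts with $|\sigma|\le t$, then}
\begin{equation}\label{e:step4}
d(x,y)\le C_1(2\cost+t)+t .
\end{equation}

Call a shortcut \emph{fresh} if it is under no root of size at most $t$. Suppose $\sigma$ and $\sigma'$ are consecutive fresh shortcuts used by the chain. Then $\sigma'$ does not meet $B_\sigma$, by (P2). By Step 3, the part of the chain between them costs at least $|\sigma|$. Hence the fresh shortcuts used have total length at most $\cost+t$. Treat them as ordinary steps and apply \eqref{e:step2}.

\medskip
\noindent{\it Step 5: $\mu(B_{d'}(x,r))\le M_0r^s$ for all $x$ and $r$.}

Consider the shortcuts with $|\sigma|>4r$ that have an endpoint at $d'$-distance less than $2r$ from $x$. Suppose there are two, $\sigma$ and $\sigma'$. They are joined by a chain of cost less than $4r$, and we may start this chain at its last visit to $\sigma$. By Step 3, $\sigma'$ meets $B_\sigma$, so $|\sigma'|<|\sigma|$ by (P2). The reverse inequality holds by symmetry. So there is at most one such shortcut.

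If $d'(x,y)\le r$, join $x$ to $y$ by a chain of distinct points of cost less than $2r$. Apply \eqref{e:step4} with $t=4r$ to the part of the chain after the exceptional shortcut, or to the whole chain if that shortcut is not used. Then $y$ is within distance $12C_1r$ of $x$ or of an endpoint of the exceptional shortcut. So $B_{d'}(x,r)$ is covered by three balls of radius $12C_1r$, which gives the bound.

\medskip
\noindent{\it Step 6: the contradiction.}
By Step 5 and (d), there is $F\subset Q_0$ with $\mu(F)\ge3\theta\mu(Q_0)$ on which $d\le Ld'$. Every shortcut $\sigma$ has an endpoint at distance at least $\ve|\sigma|$ from $F$. Otherwise two points of $F$ would satisfy $d'\le3\ve|\sigma|$ and $d\ge(1-2\ve)|\sigma|$, which is impossible since $\ve=1/(10L)$.

Let $\Sigma^*$ be the set of shortcuts for which $B(y_\sigma,K'|\sigma|)$ meets $F$. The cubes $S_\sigma$, $\sigma\in\Sigma^*$, are distinct, and Lemma \ref{l:standard}(1) applies to them. By \eqref{e:vitali}, each point of $F\cap G$ lies in at least $N$ of the balls $B(y_\sigma,K'|\sigma|)$. With \eqref{e:survive}, this gives
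\[
N\theta\mu(Q_0)\le N\mu(F\cap G)\le\sum_{\sigma\in\Sigma^*}\mu(B(y_\sigma,K'|\sigma|))\lec_{K,\ve}\mu(Q_0).
\]
The numbers $K$, $\ve$ and $\theta$ were fixed before $N$. Taking $N$ large gives a contradiction and proves the Claim.
\end{proof}

\subsection{Adding coordinates}

\begin{proof}[Proof that {\rm(d)} implies {\rm(a)}]
Let $n=\lfloor s\rfloor$. We prove the following statement by downward induction on $k=n+1,\dots,0$.
\begin{quote}
For each $\Lambda\ge1$ there are $\ve>0$ and $M$ such that every tree with top $R$ that is $\Lambda$-open for a $1$-Lipschitz map $\phi:X\to\bR^k$ has an $\ve$-atlas of weight at most $M\mu(R)$.
\end{quote}
The case $k=n+1$ is Lemma \ref{l:open}. Let $k\le n$, and let $\cT$ be such a tree. Apply Proposition \ref{p:main} to $\phi$ and $R$ with $\Theta=2\Lambda^2$, and write $\Lambda_1$ for the constant it provides. Intersect the resulting trees with $\cT$. A nonempty intersection is a tree with the same top. Those of the second kind are charted by $\phi$.

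Consider a tree of the third kind, passable for $g$. We show that it is open for the $1$-Lipschitz map $\frac12(\phi,g):X\to\bR^{k+1}$. Let $Q$ be one of its cubes, let $x\in Q$, and let $(\xi,t)\in\bR^k\times\bR$ be a unit vector. For $y\in X$ put
\[
E(y)=\xi\cdot(\phi(y)-\phi(x))+t\,(g(y)-g(x)).
\]
If $|\xi|\ge\Theta|t|$, then $|\xi|\ge\frac12$. Openness of $Q$ for $\phi$ gives $y\in B(x,\Lambda\ell(Q))$ with
\[
E(y)\ge\Big(\frac{|\xi|}{\Lambda}-|t|\Lambda\Big)\ell(Q)\ge\frac{\ell(Q)}{4\Lambda}.
\]
If $|\xi|<\Theta|t|$, then $|t|\ge1/(2\Theta)$. Using \eqref{e:pass} with the sign of $t$, we get $y\in B(x,\Lambda_1\ell(Q))$ with
\[
E(y)\ge|t|\,\ell(Q)\ge\frac{\ell(Q)}{2\Theta}.
\]
So the tree is open with constant $\max(\Lambda_1,4\Theta)$, and the inductive hypothesis gives it an atlas. Together these atlases and the trees of the first two kinds form the required atlas for $\cT$.

When $k=0$, the full tree $\Delta(R)$ is open. Lemma \ref{l:glue} with $G=R$ now shows that $s$ is an integer and that half of $R$ is bi-Lipschitz equivalent to a subset of $\bR^s$, with a constant independent of $R$. Every ball contains a cube of comparable size, so $X$ is uniformly rectifiable.
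\end{proof}

\section{Proof of Theorem \ref{t:crush}}\label{s:crush}

\begin{proof}[Proof of Theorem \ref{t:crush}]
Let $n=\lceil s\rceil$. If $q<n$, then $\cH^s(\bR^q)=0$ and (ii) holds with $g=f$. So assume $q\ge n$, and let $f:X\to\bR^q$ be $1$-Lipschitz. Implied constants may depend on $q$.

Fix a small $\delta>0$. Take $\Lambda,m$ from Lemma \ref{l:chain} with $\ve=\delta$ and $\Theta=0$, the map $\phi$ being constant. Choose $\eta\in(0,1)$ so that the layer in \eqref{e:layer} with $t=\eta$ has measure at most $\delta\mu(Q)$, and put $\omega=\delta\eta/\Lambda$.

For each subspace $V\subset\bR^q$ fix a $(2\Lambda)^{-1}$-net $\Xi(V)$ of its unit sphere, with $\lec_\Lambda1$ elements. A \emph{frame} is a sequence $(\xi_1,\dots,\xi_{q-n+1})$ with
\[
\xi_i\in\Xi(\{\xi_1,\dots,\xi_{i-1}\}^\perp)\quad\text{for each }i .
\]
There are $\lec_\Lambda1$ frames. ``Sealed for a frame'' refers to the functions $\xi_i\cdot f$. Call a cube $R$ \emph{thin} if, for some frame, the cubes sealed in $R$ cover measure at least $(1-\delta)\mu(R)$.

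Cover $B$ by boundedly many cubes $Q_0\subset B(x_0,2r)$ of a single size comparable to $r$, and at most $r$.

\medskip
\noindent{\bf Claim.} If {\rm(i)} fails for a sufficiently large $D$, depending only on $\delta,q,s,C_0$, then the thin cubes of $\Delta(Q_0)$ cover all of $Q_0$ but measure $\delta\mu(Q_0)$.
\medskip

We may assume that $Q_0$ is not thin. Let $\cT$ be the tree of cubes of $\Delta(Q_0)$ that are contained in no thin cube of $\Delta(Q_0)$. Fix a frame. Declare $Q_0$ a root, and whenever $R$ is a root, declare as roots the maximal cubes sealed in $R$ for this frame that belong to $\cT$. No root is thin, so the roots have total mass at most $\mu(Q_0)/\delta$. Each cube of $\cT$ is unsealed in the smallest root containing it. By Lemma \ref{l:unsealed} and (T2), $\cT$ has a partition of weight $\lec_\delta\mu(Q_0)$ into single cubes and trees that are passable for $\xi\cdot f$ for some member $\xi$ of the frame.

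Use (T3) to refine these partitions over all frames. Consider a resulting tree that is not a single cube, and let $P$ be the set of unit vectors $\xi$ such that the tree is passable for $\xi\cdot f$. Then $P$ meets every frame. It follows that $P\supset\Xi(V)$ for some $V$ with $\dim V\ge n$, since otherwise we could choose the vectors of a frame one at a time outside $P$. By \eqref{e:pass} and the fineness of the net, the tree is $\Lambda$-open for the composition of $f$ with the orthogonal projection onto $V$.

Since $\dim V\ge s$, Lemma \ref{l:open} applies to each of these trees. So $\cT$ has an $\ve$-atlas of weight $\lec_\delta\mu(Q_0)$, with $\ve$ independent of $f$. If the points in no thin cube had measure more than $\delta\mu(Q_0)$, Lemma \ref{l:glue} would give (i). This proves the Claim.

\medskip
Assume that (i) fails. Let $R$ be a maximal thin cube in one of the families $\Delta(Q_0)$, with frame $(\xi_i)$, and put $f_i=\xi_i\cdot f$. Mark a step if both its endpoints lie in one cube sealed in $R$. Give a marked step the cost $\delta|e|$ and an unmarked step the cost $|\partial_ef_i|+\delta|e|$. Let $d_i(x,y)$ be the infimum of the total cost of chains from $x$ to $y$, and set
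\[
h_i(y)=\inf_{x\in X}\big(f_i(x)+d_i(x,y)\big).
\]
Lemma \ref{l:chain} gives $f_i(y)-f_i(x)\le d_i(x,y)+\Lambda\omega\ell(R)$. Therefore
\[
|h_i-f_i|\le\delta\eta\ell(R),\qquad |h_i(y)-h_i(z)|\le|f_i(y)-f_i(z)|+\delta\, d(y,z),
\]
and $h_i$ is $\delta$-Lipschitz on each sealed cube. The vectors $\xi_i$ are orthonormal, so the map
\[
f_R=f+\sum_i(h_i-f_i)\,\xi_i
\]
is $(1+\sqrt q\,\delta)$-Lipschitz and satisfies $|f_R-f|\le\sqrt q\,\delta\eta\ell(R)$.

On a sealed cube $U$, there are $q-n+1$ coordinates of $f_R$ that are $\delta$-Lipschitz. Hence the image of any $Q\in\Delta(U)$ is covered by $\lec\delta^{1-n}$ sets of diameter $\lec\delta\ell(Q)$. Summing over a generation of arbitrarily small cubes, we obtain
\begin{equation}\label{e:flat}
\cH^s(f_R(U))\lec\delta^{s-n+1}\mu(U).
\end{equation}

Let $\chi_R=\min\{1,\dist(\cdot,X\setminus R)/(\eta\ell(R))\}$, and put
\[
\tilde g=f+\sum_R\chi_R\,(f_R-f),
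\]
where the sum is over the maximal thin cubes, which are disjoint. We check that $\tilde g$ is $(1+2\sqrt q\,\delta)$-Lipschitz. If $y$ and $z$ lie in the same $R$, then $\tilde g(y)-\tilde g(z)$ is a convex combination of the increments of $f$ and $f_R$, plus the term $(\chi_R(y)-\chi_R(z))(f_R-f)(z)$. This term has length at most $\sqrt q\,\delta\, d(y,z)$. For all other pairs, use the bound $\chi_R|f_R-f|\le\sqrt q\,\delta\dist(\cdot,X\setminus R)$.

By the Claim, the definition of thin cubes and the choice of $\eta$, all of $B$ but a set of measure $\lec\delta r^s$ lies in sealed cubes at points where $\chi_R=1$. There $\tilde g=f_R$. Since $0<s-n+1\le1$, estimate \eqref{e:flat} gives
\[
\cH^s(\tilde g(B))\lec\delta^{s-n+1}r^s .
\]
Finally, let
\[
g=\tilde g(x_0)+\frac{\tilde g-\tilde g(x_0)}{1+2\sqrt q\,\delta}.
\]
This map is $1$-Lipschitz, satisfies the same bound on its image, and has $|g-f|\lec\delta r$ on $B$. Taking $\delta$ small in terms of $\gamma$ gives (ii).
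\end{proof}

\begin{proof}[Proof of Corollary \ref{c:width}]
Let $B$ be a ball of radius $r$. Choose a $(cr/8)$-dense sequence $p_1,\dots,p_q$ in $B$, where $q\ge n$ depends only on $c,n,C_0$ and repetitions are allowed. The map $f=q^{-1/2}(d(p_i,\cdot))_{i\le q}$ is $1$-Lipschitz, and
\begin{equation}\label{e:kuratowski}
d(x,y)\le\sqrt q\,\|f(x)-f(y)\|_\infty+cr/4\qquad(x,y\in B).
\end{equation}
Put $t=cr/(8\sqrt q)$. We show that alternative (ii) fails for a small $\gamma=\gamma(c,n,C_0)$. Theorem \ref{t:crush} then gives (i) for every ball, which is the assertion.

Suppose that (ii) holds, and let $g$ be the resulting map, with $\gamma r\le t$. Choose $v\in[0,t)^q$ uniformly at random. The projection of $g(B)$ to a coordinate $n$-plane has measure $\lec\gamma r^n$. So the probability that some $u\in g(B)$ has $u_i\in v_i+t\bZ$ for $n$ indices $i$ is $\lec\binom qn\gamma r^n/t^n$. For small $\gamma$ this is less than $1$, and we fix $v$ for which there is no such $u$.

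Since $g(B)$ is compact, there is $\beta\in(0,t/2)$ such that every $u\in g(B)$ has $\dist(u_i,v_i+t\bZ)<\beta$ for at most $n-1$ indices. Let $\pi_i:\bR\to\bR$ be a continuous map that moves points by at most $t$ and sends each number at distance at least $\beta$ from $v_i+t\bZ$ into $v_i+t/2+t\bZ$. Put $\pi=(\pi_1,\dots,\pi_q)$, acting coordinatewise. Then $\pi\circ g$ maps $B$ continuously into the $(n-1)$-skeleton of a cubical grid, which can be triangulated. Two points of the same fiber satisfy $\|f(x)-f(y)\|_\infty\le4t$, so $d(x,y)<cr$ by \eqref{e:kuratowski}. This contradicts the hypothesis.
\end{proof}

\end{document}
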